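\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\cP{\mathcal{P}}
\def\cX{\mathcal{X}}
\def\cM{\mathcal{M}}
\def\d{\,\mathrm{d}}
\def\dH{d_{\mathrm H}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\MC}{MaxCut}

\begin{document}

\title[Distance from Transitivity and an Optimal Sampling Lemma]{Distance from Transitivity in Inhomogeneous Random Tournaments and an Optimal Sampling Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Slater index of a tournament is the least number of outcomes that must be reversed to make it transitive. We study how well the Slater index of a $W$-random tournament estimates the distance of the tournamenton $W$ from transitivity. This is an instance of a general question: how close is the optimum of a partition problem on $n$ random vertices to its optimum on the whole population? We show that the error is $O(n^{-1/2})$ for every constraint satisfaction problem with fixed arity and alphabet. This is best possible and improves the long-standing bound $O(n^{-1/4})$. In particular, $\Theta(\varepsilon^{-2})$ random vertices are necessary and sufficient to estimate the maximum cut density of a graph within $\varepsilon$, and the first sampling lemma of graph limit theory holds with exponent $\frac12$. For rankings, the method gives the error $O(\sqrt{\log n/n})$ uniformly over all tournamentons, and hence finite-sample confidence intervals. Finally, we determine all pairs of values taken by the distance from transitivity and the Kendall--Smith coefficient of consistency. This yields a triangle removal lemma for tournaments with the sharp constant.
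\end{abstract}

\maketitle

\section{Introduction}

When $n$ players are compared in pairs, the outcomes form a tournament $T_n$ on $[n]:=\{1,\dots,n\}$. We write $a_{uv}=1$ if $u$ beats $v$, and $a_{uv}=0$ otherwise. The usual purpose of the comparisons is to rank the players, so one needs to know how well any ranking can fit them. Two measures of misfit are classical. Kendall and Smith \cite{KS} count the number $N_\triangle(T_n)$ of \emph{circular triads} (directed $3$-cycles). Slater \cite{Slater} counts the \emph{upsets}, that is, the matches won by the lower-ranked player, under the best ranking. The resulting number $i(T_n)$ is the \emph{Slater index}, also known as the size of a minimum feedback arc set. It is the edit distance from $T_n$ to the transitive tournaments. We study these quantities in the following nonparametric model.

\begin{defn}[$W$-random tournament]
A \emph{tournamenton} is a measurable $W:[0,1]^2\to[0,1]$ with $W(x,y)+W(y,x)=1$. Let $\eta_1,\eta_2,\ldots$ be independent and uniform on $[0,1]$. We write $T_n\sim T(n,W)$ if, given these variables, the matches are independent and $u$ beats $v$ with probability $W(\eta_u,\eta_v)$.
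\end{defn}

Chatterjee and Bhattacharya \cite{CB} recently found the limit laws of $N_\triangle(T_n)$ in this model. They used them to build asymptotic confidence intervals for the coefficient of consistency
\[
\zeta(W):=1-8\int_{[0,1]^3}W(x,y)W(y,z)W(z,x)\d x\d y\d z .
\]
This coefficient measures the fit of a ranking only indirectly. To measure it directly, put $J:=2W-1$, and for a measurable $\pi:[0,1]\to\R$ (smaller values are better ranks) define
\begin{equation}\label{eq:iota}
\kappa(\pi):=\int_{[0,1]^2}J(x,y)\sgn(\pi(y)-\pi(x))\d x\d y,
\qquad
\iota(W):=1-\sup_\pi\kappa(\pi).
\end{equation}
We call $\iota(W)\in[0,1]$ the \emph{distance of $W$ from transitivity}. Half of it is the least probability of an upset in a random match, with ties in rank counted as half an upset. Its natural estimate is $\hat\iota_n:=4\,i(T_n)/n^2$.

Unlike the triad count, $\hat\iota_n$ is not a $U$-statistic. The best ranking is chosen after seeing the data, and the difficulty is to bound how much it overfits. The same difficulty arises for the maximum cut of a sampled graph, where it has a long history. Goldreich, Goldwasser, and Ron \cite{GGR} showed that $\mathrm{poly}(1/\varepsilon)$ random vertices determine the maximum cut density within $\varepsilon$. Alon, Fernandez de la Vega, Kannan, and Karpinski \cite{AVKK} reduced the sample size to $O(\varepsilon^{-4}\log(1/\varepsilon))$, for all Boolean constraint satisfaction problems of fixed arity. The bound $O(\varepsilon^{-4})$ was then obtained in \cite{RV,MS}. The corresponding error $n^{-1/4}$ also appears in the first sampling lemma of graph limit theory (see \cite{BCLSV} and \cite[Lemma 10.6]{Lovasz}). The natural lower bound is $n^{-1/2}$, and we know of no earlier result that closes this gap. In this paper we prove the following.

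\begin{itemize}
\item \emph{An optimal sampling lemma}: For every partition problem with fixed arity and a fixed number of classes, the optimum on $n$ random vertices is within $O(n^{-1/2})$ of the population optimum (Theorem \ref{thm:sampling}). The result holds for several objectives simultaneously and for square-integrable kernels. It gives the optimal vertex sample complexity of maximum cut, in both dense and sparse graphs, and the optimal exponent in the first sampling lemma (Corollary \ref{cor:sampling}).

\item \emph{Confidence intervals for $\iota(W)$}: The estimate $\hat\iota_n$ has error $O(\sqrt{\log n/n})$, with no assumption on $W$ (Theorem \ref{thm:slater}). This gives intervals that are valid for every $n$. The rate is optimal up to the factor $\sqrt{\log n}$.

\item \emph{The exact relation between $\iota(W)$ and $\zeta(W)$}: We determine the set of all possible pairs (Theorem \ref{thm:region}). In particular, $\iota(W)\le\sqrt{1-\zeta(W)}$. This gives the sharp constant in the removal lemma of Fox and Sudakov \cite{FS} for circular triads.
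\end{itemize}

\section{An Optimal Sampling Lemma}

\subsection{Preliminaries}
Fix integers $r\ge2$, $q\ge2$, and $d\ge1$: the arity, the number of classes, and the number of objectives. A \emph{payoff kernel} is a measurable map $U=(U_1,\dots,U_d):([0,1]\times[q])^r\to\R^d$. Its \emph{envelope} is
\[
\bar U(x_1,\dots,x_r):=\max_{j\in[d],\ a\in[q]^r}\big|U_j((x_1,a_1),\dots,(x_r,a_r))\big| .
\]
A \emph{fractional partition} is a measurable map $f=(f_1,\dots,f_q)$ from $[0,1]$ to the probability vectors on $[q]$. The sets of payoffs attainable in the population and in the sample are
\begin{align*}
\cP(U)&:=\bigg\{\sum_{a\in[q]^r}\int_{[0,1]^r}U((x_1,a_1),\dots,(x_r,a_r))\prod_{k=1}^r f_{a_k}(x_k)\d x_k\ :\ f\bigg\},\\
\cP_n(U)&:=\bigg\{\frac1{n^r}\sum_{u_1,\dots,u_r\in[n]\text{ distinct}}U((\eta_{u_1},s_{u_1}),\dots,(\eta_{u_r},s_{u_r}))\ :\ s\in[q]^n\bigg\}.
\end{align*}
We write $\dH$ for the Hausdorff distance between subsets of $\R^d$ in the norm $\|\cdot\|_\infty$.

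\subsection{Statement of the Result}

\begin{thm}\label{thm:sampling}
For every payoff kernel with $\bar U\in L^2$ and every $n\ge r$,
\begin{equation}\label{eq:main}
\E\,\dH(\cP_n(U),\cP(U))\le C_r\,\|\bar U\|_2\sqrt{\frac{q\log(qd)}{n}},
\end{equation}
where $C_r$ depends only on $r$. If $\bar U\le1$, then for every $t>0$ the distance exceeds its mean by $t$ with probability at most $e^{-nt^2/(2r^2)}$.
\end{thm}

The proof is given in Section \ref{sec:pfsampling}. We move the measure on the vertices continuously from one sample to another, and re-optimize along the way. At an optimum, each vertex lies in a class where its payoff is largest. The derivative of the optimal value therefore involves the partition only through the payoffs that it offers to a single vertex. There are too many partitions for uniform convergence, but these payoff functions are averages of the kernel, and their Rademacher complexity is $O(\sqrt n)$.

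Several ingredients have precedents. Best-response arguments appear in \cite{GGR,MS}. Rudelson and Vershynin \cite{RV} used symmetrization to bound the cut norm of a sample with additive error $O(n^{-1/2})$, but at the cost of a multiplicative constant. The derivative is computed by the envelope theorem \cite{MilSeg}, and our Gaussian comparison is a form of vector contraction \cite{Maurer}. The interpolation is what combines these with no multiplicative loss.

\subsection{Examples}
For a finite graph or constraint system, a \emph{sample} is the structure induced on $n$ independent uniform vertices, with repeated vertices treated as distinct twins. The cut norm of $K\in L^2([0,1]^2)$ is $\|K\|_\square:=\sup_{A,B}|\int_{A\times B}K|$. We write $K[\eta]$ for the $n\times n$ step function with entries $K(\eta_u,\eta_v)$ off the diagonal and $0$ on it.

\begin{corollary}\label{cor:sampling}
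The following hold, with $C$ an absolute constant.
\begin{enumerate}
\item[$(1)$] Let $G$ be a graph with $N$ vertices and $pN^2/2$ edges, and let $G_n$ be a sample. Then
\[
\E\left|\frac{\MC(G_n)}{n^2}-\frac{\MC(G)}{N^2}\right|\le C\sqrt{\frac pn}.
\]
\item[$(2)$] Give each ordered $r$-tuple of distinct variables, out of $N$, a payoff function $[q]^r\to[-1,1]$. A sample of $O_r(q\log q/\varepsilon^2)$ variables determines the largest total payoff within $\varepsilon N^r$, with probability at least $0.99$.
\item[$(3)$] For every $K\in L^2([0,1]^2)$, we have $\E\big|\|K[\eta]\|_\square-\|K\|_\square\big|\le C\|K\|_2/\sqrt n$.
\item[$(4)$] For $|K|\le1$, consider the vectors listing the $q$ class sizes and the $q^2$ integrals of $K$ over pairs of classes. The sets of such vectors for partitions of the sample and for fractional partitions of $[0,1]$ are at expected distance at most $C\sqrt{q\log q/n}$.
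\end{enumerate}
\end{corollary}

\begin{proof}
For (1) and (2), represent the vertices by $N$ equal intervals and take $d=1$. The kernel vanishes when two arguments lie in the same interval. Rounding each interval independently therefore shows that $\sup\cP(U)$ is the normalized optimum of the finite problem. In (1) the kernel is the adjacency function times $\mathbf 1\{a_1\ne a_2\}$, so $\|\bar U\|_2^2=p$. For (3), let the four classes record membership of $A$ and of $B$. For (4), take $r=2$ and $d=q+q^2$.
\end{proof}

Since $\MC(G)\ge pN^2/4$, part (1) gives relative error $\varepsilon$ once $np$ is a large multiple of $\varepsilon^{-2}$, whatever the degree sequence. Earlier subsampling theorems for sparse graphs assume nearly equal degrees \cite{BHHS} or sample non-uniformly \cite{BDV}. Part (4) covers problems with constraints on the class sizes, as in the general partition problem of \cite{GGR}. For that problem, bounds polynomial in $q/\varepsilon$ were obtained in \cite{SS}.

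\begin{remark}[Optimality]\label{rem:lower}
Consider complete bipartite graphs in which the smaller side has relative size $z\le\frac14$ or $(1+\varepsilon)z$, where $\varepsilon\le\frac12$. Their maximum cut densities differ by at least $\frac38\varepsilon z$. A sample is a function of $n$ Bernoulli variables, and the Kullback--Leibler divergence between the two cases is $O(nz\varepsilon^2)$. Hence every estimator needs $n\gtrsim1/(z\varepsilon^2)$, which matches part (1). Taking $z=\frac14$ shows that the exponent $\frac12$ cannot be improved in any of the four parts.
\end{remark}

\section{Confidence Interval for the Distance from Transitivity}

A ranking has unboundedly many classes, so Theorem \ref{thm:sampling} does not directly give the right rate for $\hat\iota_n$. The order structure, however, allows us to remove the dependence on $q$.

\begin{thm}\label{thm:slater}
For every tournamenton $W$, every $n\ge2$, and $T_n\sim T(n,W)$,
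\[
|\E\hat\iota_n-\iota(W)|\le150\sqrt{\frac{\log n}{n}} .
\]
Moreover, for every $\alpha\in(0,1)$, the interval with endpoints
\[
\hat\iota_n\pm\frac{150\sqrt{\log n}+\sqrt{8\log(2/\alpha)}}{\sqrt n}
\]
contains $\iota(W)$ with probability at least $1-\alpha$.
\end{thm}

The proof is given in Section \ref{sec:pfslater}. The optimal ranking of $W$ need not be unique, and no preliminary test is required. We have not optimized the constant, which is too large for practical sample sizes.

\begin{remark}
No estimator has worst-case error $o(n^{-1/2})$. Indeed, take two leagues of sizes $z$ and $1-z$, as in Example \ref{ex:league} below. Then $\iota(W)=1-2z(1-z)$, and the argument of Remark \ref{rem:lower} applies. We do not know whether the factor $\sqrt{\log n}$ can be removed.
\end{remark}

\section{The Distance from Transitivity and the Consistency Coefficient}

The Slater index is NP-hard to compute \cite{Alon,CTY}, whereas the number of circular triads is a function of the scores. It is therefore useful to know exactly what $\zeta(W)$ says about $\iota(W)$. For $z\in(0,1]$ and $j\in\{2,3\}$, put
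\[
S_j(z):=\lfloor1/z\rfloor z^j+(1-\lfloor1/z\rfloor z)^j,\qquad S_j(0):=0 .
\]
Both functions are increasing homeomorphisms of $[0,1]$. Define
\[
\Theta:=S_3\circ S_2^{-1},\qquad
\Gamma(u):=\begin{cases}6u-2(2u)^{3/2}&\text{if }0\le u\le\frac12,\\ 1&\text{if }\frac12<u\le1.\end{cases}
\]

\begin{thm}\label{thm:region}
A pair $(u,v)\in[0,1]^2$ equals $(\iota(W),1-\zeta(W))$ for some tournamenton $W$ if and only if $\Theta(u)\le v\le\Gamma(u)$.
\end{thm}

The proof is given in Section \ref{sec:pfregion}. The boundary is traced by two families that also occur in the study of $4$-cycles by Linial and Morgenstern \cite{LM}.

\begin{example}[Leagues]\label{ex:league}
Split $[0,1]$ into consecutive intervals of lengths $z_1,z_2,\dots$. Let $J(x,y)=0$ within an interval and $J(x,y)=\sgn(y-x)$ otherwise. Every ranking has $\kappa(\pi)\le\int|J|=1-\sum_kz_k^2$, with equality for the identity. Circular triads occur only inside leagues. Hence $\iota(W)=\sum_kz_k^2$ and $1-\zeta(W)=\sum_kz_k^3$. With $\lfloor1/z\rfloor$ leagues of size $z$ and one for the remainder, we obtain the curve $v=\Theta(u)$.
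\end{example}

\begin{example}[Carousels]\label{ex:carousel}
For $w\in[0,\frac12]$, let $J(x,y)=\sgn(y-x)$ if $|x-y|\le1-w$, and $J(x,y)=-\sgn(y-x)$ otherwise. We show in Section \ref{sec:pfregion} that $\iota(W)=2w^2$ and $1-\zeta(W)=\Gamma(2w^2)$. Thus the carousel with $w=\frac12$ and the uniform tournamenton $W\equiv\frac12$ both have $\zeta(W)=0$, although their distances from transitivity are $\frac12$ and $1$.
\end{example}

Fox and Sudakov \cite{FS} proved that $N_\triangle(T)\ge c\,i(T)^2/n$ for an absolute constant $c>0$. Theorem \ref{thm:region} identifies the best constant.

\begin{corollary}\label{cor:removal}
Every tournamenton satisfies $\iota(W)\le\sqrt{1-\zeta(W)}$. Every tournament $T$ on $n$ vertices satisfies
\[
N_\triangle(T)\ge\frac{2\,i(T)^2}{3n}+\frac{i(T)}3 ,
\]
and the constant $\frac23$ is best possible.
\end{corollary}

\begin{proof}
The Cauchy--Schwarz inequality gives $S_2^2\le S_3$, so $\Theta(u)\ge u^2$. Next, let $W$ be the step tournamenton of $T$, with value $\frac12$ on the diagonal blocks. By Lemma \ref{lem:step} below, $\iota(W)=(n+4i(T))/n^2$. Also $1-\zeta(W)=(n+24N_\triangle(T))/n^3$, and substituting gives the inequality. Finally, sample $T$ from $k$ equal leagues. By Theorem \ref{thm:slater} and the law of large numbers, both sides are $(1+o(1))n^3/(24k^2)$ in probability.
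\end{proof}

\section{Proof of Theorem \ref{thm:sampling}}\label{sec:pfsampling}

\subsection{Preparations}
Throughout, $\omega_i$ are independent uniform signs, and $g_i,g_{ia}$ are independent standard Gaussians. A variable $Z$ has \emph{variance proxy} $v$ if $\E e^{\theta Z}\le e^{\theta^2v/2}$ for all $\theta\in\R$. We use four standard facts (see \cite{BLM,LT}).
\begin{itemize}
\item[(F1)] If $Z_1,\dots,Z_k$ have variance proxy $v$, then $\E\max_j|Z_j|\le\sqrt{2v\log(2k)}$.
\item[(F2)] Suppose a function of independent variables changes by at most $c_i$ when the $i$th variable changes. Then, after centering, it has variance proxy $\frac14\sum_ic_i^2$.
\item[(F3)] For bounded $A\subset\R^n$, with suprema over $t\in A$,
\[
\E\sup\sum_i\omega_i\max(t_i,0)\le\E\sup\sum_i\omega_it_i\le\sqrt{\pi/2}\ \E\sup\sum_ig_it_i .
\]
\item[(F4)] (Sudakov--Fernique) If continuous centered Gaussian processes on a compact set satisfy $\E(Y_s-Y_t)^2\le\E(Y'_s-Y'_t)^2$ for all $s,t$, then $\E\sup Y\le\E\sup Y'$.
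\end{itemize}

We first work on a finite set $\cX$. Let $U:(\cX\times[q])^r\to\R^d$ be symmetric in its $r$ arguments, and suppose that it vanishes whenever two of their $\cX$-coordinates agree. For probability measures $m$ on $\cX\times[q]$ and $\mu$ on $\cX$, put
\[
P(m):=\int U\d m^{\otimes r},\qquad \cP(\mu):=\{P(m):m\text{ has $\cX$-marginal }\mu\}.
\]
Such an $m$ can be written as $m=\mu f$, meaning $m(x,a)=\mu(x)f_a(x)$, for a fractional partition $f$ of $\cX$. For $\lambda\in\R^d$, define
\[
h_{\lambda,m}(x,a):=\int\big\langle\lambda,U((x,a),\cdot\,)\big\rangle\d m^{\otimes(r-1)},
\qquad
\varphi_{\lambda,m}(x):=\max_{a\in[q]}h_{\lambda,m}(x,a).
\]
By symmetry, the partial derivative of $\langle\lambda,P(m)\rangle$ with respect to $m(x,a)$ is $r\,h_{\lambda,m}(x,a)$.

\subsection{Interpolation}
The key step is the following deterministic inequality.

\begin{lem}\label{lem:interp}
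Let $\nu_0,\nu_1$ be probability measures on $\cX$, and let $\nu_t:=(1-t)\nu_0+t\nu_1$. Then
\[
\dH(\cP(\nu_0),\cP(\nu_1))\le rD,\qquad
D:=\sup_{t\in[0,1],\ f,\ \|\lambda\|_1\le1}\left|\int\varphi_{\lambda,\nu_tf}\d(\nu_1-\nu_0)\right| .
\]
\end{lem}

\begin{proof}
Let $\Psi:\R^d\to\R$ be continuously differentiable with $\|\nabla\Psi\|_1\le1$, and set
\[
G(t,f):=\Psi(P(\nu_tf)),\qquad F(t):=\max_fG(t,f).
\]
The maximum is over a compact product of simplices, and $F$ is Lipschitz. Fix $t\in(0,1)$ at which $F$ is differentiable, and let $f$ be a maximizer. Write $\lambda:=\nabla\Psi(P(\nu_tf))$, $h:=h_{\lambda,\nu_tf}$, and $\varphi:=\varphi_{\lambda,\nu_tf}$. The function $G(\cdot,f)$ lies below $F$ and touches it at $t$. Therefore
\begin{equation}\label{eq:envelope}
F'(t)=\partial_tG(t,f)=r\sum_{x\in\cX}(\nu_1(x)-\nu_0(x))\sum_{a\in[q]}f_a(x)h(x,a).
\end{equation}
The derivative of $G(t,\cdot)$ with respect to $f_a(x)$ is $r\nu_t(x)h(x,a)$. Since $f$ is a maximizer, whenever $\nu_t(x)>0$ the vector $f(x)$ is supported on the classes that maximize $h(x,\cdot)$. For such $x$, the inner sum in \eqref{eq:envelope} equals $\varphi(x)$. If $\nu_t(x)=0$, then $\nu_0(x)=\nu_1(x)=0$. Hence
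\[
F'(t)=r\int\varphi\d(\nu_1-\nu_0),
\]
and integration gives
\begin{equation}\label{eq:Psi}
\Big|\max_{\cP(\nu_1)}\Psi-\max_{\cP(\nu_0)}\Psi\Big|\le rD .
\end{equation}
By mollification, \eqref{eq:Psi} holds for every $\Psi$ that is $1$-Lipschitz for $\|\cdot\|_\infty$. Take $\Psi(v)=-\|v-p\|_\infty$, with $p$ in either of the two sets. This shows that $p$ is within $rD$ of the other set.
\end{proof}

\subsection{Doubling the Sample}
Let $X_1,X_2,\ldots$ be independent with law $\mu$ on $\cX$, and let $\mu_n$ be the empirical measure of the first $n$ of them. Let $\cM_n$ be the set of probability measures on $\cX\times[q]$ whose $\cX$-marginal is at most $2\mu_{2n}$. Define
\[
R_n:=\E\sup_{\|\lambda\|_1\le1,\ m\in\cM_n}\ \sum_{i=1}^n\omega_i\,\varphi_{\lambda,m}(X_i),
\]
where the expectation is over both the sample and the signs.

\begin{lem}\label{lem:double}
For every $n\ge1$,
\[
\E\,\dH(\cP(\mu_n),\cP(\mu))\le2r\sum_{k=0}^\infty\frac{R_{2^kn}}{2^kn}.
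\]
\end{lem}

\begin{proof}
Every measure on the segment from $\mu_n$ to $\mu_{2n}$ is at most $2\mu_{2n}$. Thus Lemma \ref{lem:interp} gives
\[
\dH(\cP(\mu_n),\cP(\mu_{2n}))\le\frac r{2n}\sup_{\|\lambda\|_1\le1,\ m\in\cM_n}\bigg|\sum_{i=1}^n\big(\varphi_{\lambda,m}(X_i)-\varphi_{\lambda,m}(X_{n+i})\big)\bigg| .
\]
Although $\cM_n$ depends on the sample, it is unchanged when $X_i$ and $X_{n+i}$ are exchanged. We may therefore multiply the $i$th summand by $\omega_i$ without changing the expectation. The class contains the zero function (take $\lambda=0$), so $\E\sup|\sum_i\omega_i\varphi_{\lambda,m}(X_i)|\le2R_n$. The same holds with $X_{n+i}$ in place of $X_i$. Hence
\[
\E\,\dH(\cP(\mu_n),\cP(\mu_{2n}))\le2rR_n/n .
\]
Now sum over the sample sizes $n,2n,4n,\dots$. Comparing the same $f$ under two measures gives $\dH(\cP(\mu_N),\cP(\mu))\le r\|\bar U\|_\infty\|\mu_N-\mu\|_1$, whose expectation tends to zero.
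\end{proof}

\begin{lem}\label{lem:rad}
Let $\sigma^2:=\int\bar U^2\d\mu^{\otimes r}$. Then $R_n\le2^{r-1}\sigma\sqrt{\pi nq\log(2dq^{r-1})}$.
\end{lem}

\begin{proof}
Condition on the sample. For two parameter choices,
\[
|\varphi_{\lambda,m}(x)-\varphi_{\lambda',m'}(x)|^2\le\sum_{a\in[q]}|h_{\lambda,m}(x,a)-h_{\lambda',m'}(x,a)|^2 .
\]
By (F3) and (F4), the conditional expectation in $R_n$ is at most $\sqrt{\pi/2}$ times the expected supremum of $\sum_{i\le n}\sum_ag_{ia}h_{\lambda,m}(X_i,a)$. For $j\in[d]$, $y\in\cX^{r-1}$, and $b\in[q]^{r-1}$, let
\[
Z_j(y,b):=\sum_{i=1}^n\sum_{a\in[q]}g_{ia}\,U_j\big((X_i,a),(y_1,b_1),\dots,(y_{r-1},b_{r-1})\big).
\]
Uniformly over $\|\lambda\|_1\le1$ and $m\in\cM_n$,
\[
\sum_{i,a}g_{ia}h_{\lambda,m}(X_i,a)=\sum_j\lambda_j\int Z_j\d m^{\otimes(r-1)}
\le2^{r-1}\int\max_{j,b}|Z_j(y,b)|\d\mu_{2n}^{\otimes(r-1)}(y).
\]
Each $Z_j(y,b)$ is Gaussian with variance at most $q\sum_{i\le n}\bar U(X_i,y)^2$. Apply (F1) for each $y$, and then Jensen's inequality in $y$ and in the sample. The result follows because $\E\,\bar U(X_{i_1},\dots,X_{i_r})^2$ equals $\sigma^2$ for distinct indices and $0$ otherwise.
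\end{proof}

\subsection{Completing the Proof}
Still in the finite setting, let $\cP_n$ be the set of payoffs of the assignments $s\in[q]^n$ to $X_1,\dots,X_n$. The payoff of $s$ is $P(\frac1n\sum_i\delta_{(X_i,s_i)})$, so $\cP_n\subset\cP(\mu_n)$.

Conversely, given $f$, draw $s_i$ from $f(X_i)$ independently. The expected payoff is $P(\mu_nf)$, since tuples with a repeated index contribute zero. Changing $s_i$ changes each coordinate of the payoff by at most
\[
c_i:=\frac{2r}{n^r}\sum_{i_2,\dots,i_r\in[n]}\bar U(X_i,X_{i_2},\dots,X_{i_r}).
\]
By (F1) and (F2), some $s$ has payoff within $(\frac12\log(2d)\sum_ic_i^2)^{1/2}$ of $P(\mu_nf)$. This bound does not depend on $f$, and Jensen's inequality gives $\E\sum_ic_i^2\le4r^2\sigma^2/n$. Thus
\[
\E\,\dH(\cP_n,\cP(\mu_n))\le r\sigma\sqrt{2\log(2d)/n}.
\]
Together with Lemmas \ref{lem:double} and \ref{lem:rad}, this proves \eqref{eq:main} in the finite setting, with a constant independent of $\cX$.

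Now let $U$ be a general payoff kernel. Averaging over the permutations of its arguments changes neither $\cP(U)$ nor $\cP_n(U)$, and does not increase $\|\bar U\|_2$. So assume that $U$ is symmetric. Divide $[0,1]$ into $2^k$ equal intervals. Let $U^{(k)}$ be obtained by averaging $U$ over the resulting cells, and then setting it to zero on the cells with a repeated interval. By Jensen's inequality, the envelope of $U^{(k)}$ has $L^2$ norm at most $\|\bar U\|_2$. Hence \eqref{eq:main} holds for $U^{(k)}$ with the same right side. Both $\dH(\cP(U),\cP(U^{(k)}))$ and $\E\,\dH(\cP_n(U),\cP_n(U^{(k)}))$ are at most the $L^1$ norm of the envelope of $U-U^{(k)}$, which tends to zero. This proves \eqref{eq:main}.

Finally, if $\bar U\le1$, then changing one $\eta_u$ moves every sample payoff by at most $2r/n$. The tail bound follows from (F2). \qed

\section{Proof of Theorem \ref{thm:slater}}\label{sec:pfslater}

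We first suppose that $J$ is a step function, with a finite set $\cX$ of at least two steps whose lengths are given by $\mu$. By antisymmetry, $J(x,x)=0$ for $x\in\cX$. Use the notation of Section \ref{sec:pfsampling} with $r=2$, $d=1$, $q=|\cX|$, and the symmetric kernel
\[
U((x,a),(y,b)):=J(x,y)\sgn(b-a).
\]
Define the sample optimum without match noise by
\[
\kappa_n:=\frac1{n^2}\max_{\pi}\sum_{u\ne v}J(\eta_u,\eta_v)\sgn(\pi(v)-\pi(u)),
\]
where $\pi$ ranges over the permutations of $[n]$.

\begin{lem}\label{lem:step}
For a step function $J$, the supremum in \eqref{eq:iota} is attained by a ranking that is constant on steps and gives different steps different ranks. Moreover, $1-\iota(W)=\max\cP(\mu)$ and $\kappa_n=\max\cP(\mu_n)$.
\end{lem}

\begin{proof}
Given $\pi$, choose an independent uniform point in each step. Rank the steps by the values of $\pi$ at these points, breaking ties at random. Since $J(x,x)=0$, the expected value of $\kappa$ for the new ranking is $\kappa(\pi)$. In the same way, every element of $\cP(\mu)$ is an average of values of $\kappa$ at rankings of the steps. Every such value lies in $\cP(\mu)$. The same argument applies to the sample, with $\mu_n$ in place of $\mu$.
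\end{proof}

The next bound replaces Lemma \ref{lem:rad} and does not depend on $q$. The reason is that $\varphi_{\lambda,m}$ is now a maximum of partial sums, which can be unwound one term at a time.

\begin{lem}\label{lem:order}
For this kernel, $R_n\le3\sqrt{2n\log(4n)}+2$.
\end{lem}

\begin{proof}
Condition on the sample. Fix $|\lambda|\le1$ and $m\in\cM_n$. Write $h:=h_{\lambda,m}$ and $m_a:=m(\cdot,a)$. Then
\[
h(x,a+1)-h(x,a)=-\lambda\int J(x,y)\d(m_a+m_{a+1})(y).
\]
The measures $\sum_{a<k}(m_a+m_{a+1})$, for $k=1,\dots,q$, increase from zero and have mass at most $2$. Join them by line segments, parametrize the resulting path by its mass, and keep it constant after its last point. This gives an increasing path of measures $(\rho_t)_{0\le t\le2}$ with
\[
\varphi_{\lambda,m}(x)=h(x,1)+\max_{0\le t\le2}\Big(-\lambda\int J(x,y)\d\rho_t(y)\Big).
\]
The function inside the maximum is $1$-Lipschitz in $t$. For $1\le k\le n$, define
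\[
\xi_k(x):=-\lambda\int J(x,y)\d\big(\rho_{2k/n}-\rho_{2(k-1)/n}\big)(y),
\qquad
\psi_k:=\max(\xi_k+\psi_{k+1},0),
\]
where $\psi_{n+1}:=0$. Then $\psi_1=\max_{0\le k\le n}(\xi_1+\dots+\xi_k)$, and so
\begin{equation}\label{eq:grid}
|\varphi_{\lambda,m}-h(\cdot,1)-\psi_1|\le2/n .
\end{equation}

For a function $\psi$ depending on $(\lambda,m)$, let $\mathcal R(\psi):=\E_\omega\sup_{\lambda,m}\sum_{i\le n}\omega_i\psi(X_i)$. By (F3),
\[
\mathcal R(\psi_k)\le\mathcal R(\xi_k+\psi_{k+1})\le\mathcal R(\xi_k)+\mathcal R(\psi_{k+1}).
\]
Let $Z:=\max_{l\le2n}|\sum_{i\le n}\omega_iJ(X_i,X_l)|$. All the measures above are supported on $\{X_1,\dots,X_{2n}\}$, and the one defining $\xi_k$ has mass at most $2/n$. Hence $\mathcal R(\xi_k)\le\frac2n\E_\omega Z$ and $\mathcal R(h(\cdot,1))\le\E_\omega Z$. Summing over $k$ and using \eqref{eq:grid} gives $\mathcal R(\varphi_{\lambda,m})\le3\,\E_\omega Z+2$. By (F1), $\E_\omega Z\le\sqrt{2n\log(4n)}$.
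\end{proof}

For $n\ge2$ we have $\log(2^{k+2}n)\le(k+3)\log n$. Also $\sum_{k\ge0}2^{-k/2}\sqrt{k+3}<7.75$. Lemmas \ref{lem:double}, \ref{lem:step}, and \ref{lem:order} therefore give
\begin{equation}\label{eq:kappan}
\E|\kappa_n-(1-\iota(W))|\le132\sqrt{\frac{\log n}n}+\frac{16}n .
\end{equation}
Replacing $J$ by $J'$ changes $\iota(W)$ by at most $\|J-J'\|_1$, and changes $\kappa_n$ by at most this amount in expectation. Approximation by step functions thus extends \eqref{eq:kappan} to all tournamentons.

It remains to add the randomness of the matches. Counting upsets gives
\[
1-\frac1n-\hat\iota_n=\frac1{n^2}\max_\pi\sum_{u\ne v}(a_{uv}-a_{vu})\sgn(\pi(v)-\pi(u)).
\]
Condition on $\eta_1,\dots,\eta_n$. For each $\pi$, the normalized sum has as its mean the corresponding sum in $\kappa_n$. After centering, it has variance proxy $2/n^2$ by (F2). Since $2\cdot n!\le n^n$, (F1) yields
\[
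\E\Big|1-\frac1n-\hat\iota_n-\kappa_n\Big|\le2\sqrt{\frac{\log n}n}.
\]
Combining this with \eqref{eq:kappan} and $17/n\le15\sqrt{\log n/n}$ proves the first assertion.

For the second, realize each match through an independent uniform coin. Group $\eta_u$ with the coins of the matches $\{u,v\}$, $v<u$. Changing one group affects only the matches of one player, and so changes $\hat\iota_n$ by at most $4/n$. By (F2), $\P(|\hat\iota_n-\E\hat\iota_n|>t)\le2e^{-nt^2/8}$, which gives the stated interval. \qed

\section{Proof of Theorem \ref{thm:region}}\label{sec:pfregion}

Let $s(x):=\int_0^1J(x,y)\d y$ be the score function, and write $J_{kl}:=J(\eta_k,\eta_l)$. Expand $\E(1+J_{12})(1+J_{23})(1+J_{31})$. The terms of odd degree vanish by antisymmetry, and so
\begin{equation}\label{eq:zeta}
\zeta(W)=3\|s\|_2^2=\E\big[J_{12}J_{13}+J_{21}J_{23}+J_{31}J_{32}\big].
\end{equation}
We write $[t]_c:=\max(-c,\min(t,c))$.

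\subsection{The Lower Boundary}
We use Razborov's theorem \cite{Razborov} in the following form. If a symmetric measurable $H:[0,1]^2\to[0,1]$ has $\int H=1-S_2(z)$, then
\begin{equation}\label{eq:razborov}
\int H(x,y)H(y,w)H(x,w)\d x\d y\d w\ge1-3S_2(z)+2S_3(z).
\end{equation}
Both $\iota$ and $\zeta$ are continuous in $L^1$, and $\Theta$ is continuous. So we may assume that $J$ is a step function.

Among the antisymmetric $[-1,1]$-valued step functions with the same steps and the same scores as $J$, let $J^*$ minimize $\int|J^*|$. This is a linear program. By duality, there is a step function $g$ such that, with $\Delta(x,y):=g(x)-g(y)$, each value $J^*(x,y)$ minimizes $|t|-t\Delta(x,y)$ over $t\in[-1,1]$. Consequently,
\begin{equation}\label{eq:slack}
J^*\Delta\ge0,\qquad J^*=0\ \text{ if }|\Delta|<1,\qquad J^*=\sgn\Delta\ \text{ if }|\Delta|>1 .
\end{equation}

\begin{lem}\label{lem:flow}
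We have $\iota(W)\le1-\int|J^*|$.
\end{lem}

\begin{proof}
Let $\theta$ be uniform on $[0,1]$, and put $\pi_\theta:=-\lfloor g+\theta\rfloor$. Then $\E\sgn(\pi_\theta(y)-\pi_\theta(x))=[\Delta(x,y)]_1$. Equality of the scores gives $\int(J-J^*)\Delta=0$. Therefore
\[
\E\kappa(\pi_\theta)=\int J[\Delta]_1=\int J^*[\Delta]_1+\int(J-J^*)([\Delta]_1-\Delta).
\]
By \eqref{eq:slack}, the first integral on the right equals $\int|J^*|$. The second integrand vanishes where $|\Delta|\le1$. Both of its factors are nonpositive where $\Delta>1$, and both are nonnegative where $\Delta<-1$. Hence $\sup_\pi\kappa(\pi)\ge\int|J^*|$.
\end{proof}

Since $J$ and $J^*$ have the same scores, we may evaluate \eqref{eq:zeta} with $J^*$. The expression inside the expectation is symmetric in the three points, so label them in decreasing order of $g$. By \eqref{eq:slack}, the numbers $a:=J^*_{12}$, $b:=J^*_{23}$, and $c:=J^*_{13}$ then lie in $[0,1]$. The expression equals $ac-ab+bc$, and
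\[
ac-ab+bc\le\tfrac12(a+b+c-abc).
\]
Indeed, both sides are multilinear, and the inequality holds at the eight vertices of the cube. Let $H:=|J^*|$, and choose $z$ with $\int H=1-S_2(z)$. Taking expectations and applying \eqref{eq:razborov} gives
\[
\zeta(W)\le\tfrac12\big(3(1-S_2(z))-(1-3S_2(z)+2S_3(z))\big)=1-S_3(z).
\]
By Lemma \ref{lem:flow}, $\iota(W)\le S_2(z)$. As $\Theta$ is increasing, $\Theta(\iota(W))\le S_3(z)\le1-\zeta(W)$.

\subsection{The Upper Boundary}
Fix a ranking $\pi$ and $c\in[0,1]$. For $k=1,2$, let $Q_k$ be the quantile of $\pi(\eta_k)$ in its own distribution, with atoms broken by independent uniform variables. Then $V_k:=1-2Q_k$ is uniform on $[-1,1]$, and $\tau:=\sgn(V_1-V_2)$ satisfies $\E[J_{12}\tau]=\kappa(\pi)$.

Put $B_k:=[V_k]_c$. Almost surely $B_1-B_2=\tau|B_1-B_2|$ and $|B_1-B_2|\le2c$, so
\[
J_{12}(B_1-B_2)\ge\tau(B_1-B_2)-2c(1-J_{12}\tau).
\]
Take expectations, using antisymmetry and $\E[\tau\mid V_1]=V_1$. This gives
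\[
\E[s(\eta_1)B_1]\ge\E[V_1B_1]-c(1-\kappa(\pi)).
\]
Direct integration shows that $\E[V_1B_1]=\frac c2-\frac{c^3}6$ and $\E B_1^2=c^2-\frac{2c^3}3$. Hence, by \eqref{eq:zeta},
\[
\zeta(W)\ge6\,\E[s(\eta_1)B_1]-3\,\E B_1^2\ge1-(1-c)^3-6c(1-\kappa(\pi)).
\]
Taking the supremum over $\pi$ yields $1-\zeta(W)\le(1-c)^3+6c\,\iota(W)$. The choice $c=\max(1-\sqrt{2\iota(W)},0)$ gives $1-\zeta(W)\le\Gamma(\iota(W))$.

\subsection{Attaining the Whole Region}
For the carousel of Example \ref{ex:carousel}, $s(x)=[1-2x]_{1-2w}$. By \eqref{eq:zeta},
\[
1-\zeta(W)=12w^2-16w^3=\Gamma(2w^2).
\]
The identity ranking has $\kappa=1-2w^2$, so $\iota(W)\le2w^2$. Since $\Gamma$ is strictly increasing on $[0,\frac12]$, the upper boundary forces equality.

Now fix $u\in[0,1]$. Let $J_0$ be the league kernel of Example \ref{ex:league} with $S_2(z)=u$, or the transitive kernel $\sgn(y-x)$ if $u=0$. If $u\le\frac12$, let $J_1$ be the carousel kernel with $2w^2=u$. Otherwise, let $J_1$ be $2(1-u)$ times the carousel kernel with $w=\frac12$. For both $J_0$ and $J_1$, the identity ranking is optimal and has $\kappa=1-u$. Since $\kappa(\pi)$ is linear in $J$, the same is true of every convex combination of them. Along this segment, $\iota$ is constantly $u$, while $1-\zeta$ moves continuously from $\Theta(u)$ to $\Gamma(u)$. \qed

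\begin{thebibliography}{99}
\small

\bibitem{Alon} N. Alon, Ranking tournaments, \emph{SIAM J. Discrete Math.} 20 (2006), 137--142.

\bibitem{AVKK} N. Alon, W. Fernandez de la Vega, R. Kannan, and M. Karpinski, Random sampling and approximation of MAX-CSPs, \emph{J. Comput. System Sci.} 67 (2003), 212--243.

\bibitem{BHHS} B. Barak, M. Hardt, T. Holenstein, and D. Steurer, Subsampling mathematical relaxations and average-case complexity, \emph{SODA}, 2011.

\bibitem{BDV} A. Bhaskara, S. Daruki, and S. Venkatasubramanian, Sublinear algorithms for MAXCUT and correlation clustering, \emph{ICALP}, 2018.

\bibitem{BCLSV} C. Borgs, J. T. Chayes, L. Lov\'asz, V. T. S\'os, and K. Vesztergombi, Convergent sequences of dense graphs I: Subgraph frequencies, metric properties and testing, \emph{Adv. Math.} 219 (2008), 1801--1851.

\bibitem{BLM} S. Boucheron, G. Lugosi, and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

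\bibitem{CTY} P. Charbit, S. Thomass\'e, and A. Yeo, The minimum feedback arc set problem is NP-hard for tournaments, \emph{Combin. Probab. Comput.} 16 (2007), 1--4.

\bibitem{CB} S. Chatterjee and B. B. Bhattacharya, Transitivity in inhomogeneous random tournaments, arXiv:2606.02340, 2026.

\bibitem{FS} J. Fox and B. Sudakov, Unavoidable patterns, \emph{J. Combin. Theory Ser. A} 115 (2008), 1561--1569.

\bibitem{GGR} O. Goldreich, S. Goldwasser, and D. Ron, Property testing and its connection to learning and approximation, \emph{J. ACM} 45 (1998), 653--750.

\bibitem{KS} M. G. Kendall and B. Babington Smith, On the method of paired comparisons, \emph{Biometrika} 31 (1940), 324--345.

\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.

\bibitem{LM} N. Linial and A. Morgenstern, On the number of 4-cycles in a tournament, \emph{J. Graph Theory} 83 (2016), 266--276.

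\bibitem{Lovasz} L. Lov\'asz, \emph{Large Networks and Graph Limits}, American Mathematical Society, 2012.

\bibitem{MS} C. Mathieu and W. Schudy, Yet another algorithm for dense max cut: go greedy, \emph{SODA}, 2008.

\bibitem{Maurer} A. Maurer, A vector-contraction inequality for Rademacher complexities, \emph{Algorithmic Learning Theory}, 2016.

\bibitem{MilSeg} P. Milgrom and I. Segal, Envelope theorems for arbitrary choice sets, \emph{Econometrica} 70 (2002), 583--601.

\bibitem{Razborov} A. A. Razborov, On the minimal density of triangles in graphs, \emph{Combin. Probab. Comput.} 17 (2008), 603--618.

\bibitem{RV} M. Rudelson and R. Vershynin, Sampling from large matrices: an approach through geometric functional analysis, \emph{J. ACM} 54 (2007), Article 21.

\bibitem{SS} A. Shapira and H. Stagni, A tight bound for testing partition properties, \emph{SODA}, 2024.

\bibitem{Slater} P. Slater, Inconsistencies in a schedule of paired comparisons, \emph{Biometrika} 48 (1961), 303--312.

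\end{thebibliography}

\end{document}
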